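\documentclass[10pt, a4paper, oneside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\boT}{\mathcal{T}}
\newcommand{\boX}{\mathcal{X}}
\newcommand{\boK}{\mathcal{K}}
\newcommand{\boA}{\mathcal{A}}
\newcommand{\boM}{\mathcal{M}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Polynomial mixing of the Weil--Petersson flow]
{Distortion of large spheres in Teichm\"uller space, and polynomial mixing of the Weil--Petersson flow}
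\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The geodesic flow of the Weil--Petersson metric on a moduli space of Riemann surfaces is known to be mixing. It mixes exponentially fast on the two moduli spaces of complex dimension one, and no faster than polynomially on all the others. We prove the corresponding upper bound: on every moduli space, the correlations of H\"older functions, of any order, decay at a polynomial rate. The proof rests on a distortion estimate for spheres which is insensitive to almost flat directions.
\end{abstract}

\maketitle

\section{Introduction}

On a closed manifold of negative curvature, the geodesic flow is ergodic for the Liouville measure, by the classical argument of Hopf and Anosov. Moreover, the correlations of H\"older functions decay exponentially fast \cite{Dol, Liv}.

These two statements react differently when hyperbolicity degenerates. Ergodicity can often be recovered from Pesin theory, even in the presence of singularities \cite{KS}, but such proofs give no rate. A rate is usually extracted from a detailed description of the trajectories in the region where the degeneracy occurs. This has been carried out, for instance, for some surfaces of nonpositive curvature in \cite{LMM}. In higher dimension, such a description is rarely available.

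The moduli space $\boM_{g,n}$ of Riemann surfaces of genus $g$ with $n$ punctures, $3g-3+n>0$, carries two classical geodesic flows whose hyperbolicity degenerates at infinity. The Teichm\"uller flow is exponentially mixing. This was shown in \cite{AGY} for strata of abelian differentials through a coding, and by Avila and Gou\"ezel \cite{AG} for all algebraic measures through a geometric method. Much less is known about the geodesic flow of the Weil--Petersson metric. This metric has finite volume and negative curvature, but it is incomplete. Its curvature is not bounded below and, when $3g-3+n\geq 2$, it is not bounded away from $0$ either. Burns, Masur and Wilkinson \cite{BMW} proved that the flow is nevertheless ergodic, and even Bernoulli. With Matheus, they then showed that it is exponentially mixing on $\boM_{1,1}$ and $\boM_{0,4}$ \cite{BMMW2}, and that on any other moduli space its rate of mixing is at most polynomial \cite{BMMW1}. This left open the question whether a polynomial rate actually holds there. We answer it positively.

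\begin{mainthm}
Let $3g-3+n>0$, and let $\Phi_t$ be the Weil--Petersson geodesic flow on $T^1\boM_{g,n}$, with its Liouville probability measure $\mu$. For every $\theta\in(0,1]$ there exist $\alpha>0$ and $C>0$ such that, for all bounded $\theta$-H\"older functions $f_0,f_1$ and all $t>0$,
\[
\left|\int f_0\cdot f_1\circ\Phi_t\dd\mu-\int f_0\dd\mu\int f_1\dd\mu\right|
\leq C\norm{f_0}_\theta\norm{f_1}_\theta\, t^{-\alpha}.
\]
\end{mainthm}

The same holds for correlations of any order (Theorem \ref{thm_main}). For $3g-3+n\geq2$, we are not aware of any earlier rate, however slow, either for mixing or for the ergodic theorem. By \cite{BMMW1}, a power of $t$ is the correct type of bound in these cases.

The proof has some features in common with \cite{AG}. One works in the noncompact space itself, without coding. Functions are averaged along the leaves of one foliation, and regularity is only used across those leaves. Stable vectors are never expanded, so that the contraction collected in compact sets is never lost, and the excursions to infinity are paid for by a weight built from the systole. Two features of the Teichm\"uller flow used in \cite{AG} have no analogue here: it has no distortion, and it returns exponentially fast to compact sets. Most of our work goes into replacing them. In particular, we construct no quasi-compact operator, in accordance with \cite{BMMW1}.

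The exponent $\alpha$ we obtain is small, and we do not determine the optimal one. It would be interesting to know whether the correlations are integrable in time, and whether the central limit theorem holds.

A consequence of the theorem is a power saving in the ergodic theorem. If $f$ is bounded and H\"older, and $\alpha<1$ is as above, then
\[
\frac1T\int_0^T f(\Phi_t x)\dd t=\int f\dd\mu+O_x(T^{-\alpha/4})
\]
for almost every $x$. Indeed, the left hand side has variance $O(T^{-\alpha})$, and one applies the Borel--Cantelli lemma along $T_j=j^{4/\alpha}$.

\section{Statements of results}

Let $\boT$ be the Teichm\"uller space of type $(g,n)$, of real dimension $N=6g-6+2n$, with the Weil--Petersson metric. We write $d$ for the distance and $R$ for the curvature tensor. For $m\in\boT$, let $\sys(m)$ be the length of the shortest closed geodesic of the hyperbolic surface $m$. The next proposition lists the geometric facts we use.

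\begin{prop}\label{prop_geometry}
There exist a finite index subgroup $\Gamma$ of the mapping class group, acting freely on $\boT$, and constants $c_0\in(0,1]$, $\beta\geq3$, $C>0$, such that the function $\rho=c_0\min(1,\sqrt{\sys})$ has the following properties.
\begin{enumerate}
\item The space $\boT$ is geodesically convex and $\mathrm{CAT}(0)$. Each exponential map is a diffeomorphism from its domain onto $\boT$.
\item The function $\rho$ is $1$-Lipschitz. For small $s$, the set $\{\rho\geq s\}/\Gamma$ is compact and connected.
\item The set $\{\rho\leq s\}/\Gamma$ has volume at most $Cs^4$, and the injectivity radius of $\boT/\Gamma$ is everywhere at least $\rho^\beta/C$.
\item We have $\norm{\nabla^jR}\leq C\rho^{-2-j}$ for $j=0,1,2$.
\item All sectional curvatures are at most $-\rho^\beta/C$.
\end{enumerate}
\end{prop}

None of this is new. Item (1) is in \cite{Wol87}. Item (2) combines the bound on gradients of length functions \cite{Wol08}, Mumford's compactness theorem, and the fact that $\boT$ retracts onto its thick part \cite{JW}. Item (3) is checked in \cite{BMW}, in terms of the distance to the boundary, which is comparable to $\rho$. Items (4) and (5) are due to Wolpert \cite{Wol17, Wol19}. We give short proofs of these last two in the appendix.

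Almost every unit vector $x$ is tangent to a geodesic $\gamma_x$ defined for all times \cite{BMW}. Let $\boX\subset T^1\boT$ be the set of these vectors, and let $M=\boX/\Gamma$. The flow $\Phi_t$ preserves the Liouville probability measure $\mu$ on $M$. We regard functions on $M$, and in particular functions on $T^1\boM_{g,n}$, as $\Gamma$-invariant functions on $\boX$. They are taken to be real valued. The norm $\norm{f}_\theta$ is the sum of $\sup|f|$ and of the $\theta$-H\"older constant of $f$ for the Sasaki distance on $T^1\boT$.

\begin{thm}\label{thm_main}
For every $\theta\in(0,1]$ there exists $\alpha>0$ with the following property. For every $k\geq1$ there exists $C$ such that, for all functions $f_0,\dots,f_k$ on $M$ and all $t_0<\dots<t_k$,
\[
\left|\int\prod_{i=0}^k f_i\circ\Phi_{t_i}\dd\mu-\prod_{i=0}^k\int f_i\dd\mu\right|
\leq C\Bigl(\min_{i<k}\,(t_{i+1}-t_i)\Bigr)^{-\alpha}\prod_{i=0}^k\norm{f_i}_\theta.
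\]
\end{thm}

\begin{rmk}
The value of $\beta$ only affects $\alpha$. On the other hand, the two exponents $4$ in items (3) and (4) matter. Together, they say that the integral of $\norm{\nabla^2R}$ diverges at most logarithmically at infinity. This is the only sharp information on the cusps that enters the proof. In particular, we never describe how a geodesic moves between the boundary strata.
\end{rmk}

\emph{Notations.}
We write $\pi x=\gamma_x(0)$, and $\rho(x)=\rho(\pi x)$, and similarly for other functions on $\boT$. The geodesic segment between $p$ and $q$ is $[p,q]$, and $d_p=d(p,\cdot)$. The norms $\norm{\cdot}_1$ and $\norm{\cdot}_2$ in Sections 3 to 7 are those of $L^1(\mu)$ and $L^2(\mu)$, and $\Cov$ is the covariance for $\mu$. The letter $T$ stands for a sufficiently large time, and
\[
\ell=\sqrt T.
\]
Constants called $C$ may differ at each occurrence, and never depend on $T$.

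\smallskip

\emph{Sketch of the proof.}
Spheres centered at $\gamma_x(T)$ play the role of stable leaves. Given a function $f$ of the beginning of the trajectory, let $\Pi_af$ be its average over a piece of stable leaf which is small at time $a$. These averages almost form a reverse martingale in $a$, so two of them, at distant times, are close in $L^2$. Averages over nearby leaves can be compared, as in the compactness step of \cite{AG}. It follows that $\Pi_af$ essentially depends only on the trajectory around time $a$. We thus get a function which is almost determined by the past, and also almost determined by the future. This part is a finite time version of the Rokhlin--Sinai approach to the $K$-property \cite{RS}.

It remains to see that such a function is almost constant. Hopf's argument does this at a small scale $r$, away from the trajectories along which the distortion at scale $r$ is large. To pass from scale $r$ to scale $1$ we need $1/r$ steps. The bad trajectories must therefore have measure much smaller than $r$. This threshold is familiar from local ergodicity theorems for billiards \cite{SC, LW}. A bound of the form $r^{\epsilon}$, which is all that general polynomial estimates give, would be useless.

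Two observations give the bound $r^{1+\epsilon}$. First, the derivative of the Jacobian involves the inverse of the angle between stable and unstable directions, over which we have little control. But curvature has a sign, so that its derivative is small in almost flat directions. An identity for the Riccati equation shows that the two effects compensate on average. Distortion is then bounded by $\sqrt{VW}$, where $V$ and $W$ are the integrals of $\rho^{-4}$ and of $1$ along the trajectory, discounted by the contraction. Second, the invariance of $\mu$ shows that $V$ is almost integrable over compact sets, and that $W$ is slightly better than integrable.

\smallskip

Section \ref{sec_general} reduces Theorem \ref{thm_main} to two propositions. Distortion is studied in Section \ref{sec_distortion}, and the tail of the weight $\sqrt{VW}$ in Section \ref{sec_recurrence}. The two propositions are then proved in Sections \ref{sec_averages} and \ref{sec_hopf}.

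\section{Proof of the main theorem: the soft part}\label{sec_general}

\subsection{Geometric prerequisites}

By Proposition \ref{prop_geometry}, geodesics starting from $m$ exist for a time at least $\rho(m)$. By Rauch's theorem, $\exp_m$ is $C$-bi-Lipschitz on the ball of radius $\rho(m)/2$.

For small $\eta$, let $s=\eta^{\beta+5}$ and take a maximal $s$-separated subset of $\{\rho\geq\eta\}/\Gamma$. The balls of radius $s$ around its points cover $\{\rho\geq\eta\}/\Gamma$, the concentric balls of radius $10s$ are embedded, and there are at most $Cs^{-N}$ of them. We call this family the \emph{$\eta$-covering}.

For $p\neq m$, let $J(p,m)$ be the density of the volume in polar coordinates at $p$. Thus $\dd m=J(p,m)\dd v\dd t$ for $m=\exp_p(tv)$, $|v|=1$. Let $U(p,m)$ be the Hessian of $d_p$ at $m$, seen as a symmetric operator on the orthogonal complement of $\nabla d_p(m)$.

\begin{lem}\label{lem_riccati}
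If $p'\in[p,m]$ and $L=d(p',m)>0$, then
\begin{equation}\label{eq_forget}
\norm{U(p,m)-U(p',m)}\leq 1/L.
\end{equation}
Moreover, with $t=d(p,m)$,
\begin{equation}\label{eq_U}
\max\bigl(1/t,\ \rho(m)^{\beta+1}/C\bigr)\leq U(p,m)\leq C/\min(t,\rho(m)).
\end{equation}
\end{lem}
\begin{proof}
Norms of Jacobi fields are convex. Let $\xi$ and $\xi_1$ be the normal Jacobi fields equal to a unit vector $w$ at $m$, and vanishing respectively at $p$ and at $p'$. Their difference vanishes at $m$ and has norm at most $1$ at $p'$. Its derivative at $m$, which is $(U(p,m)-U(p',m))w$, therefore has norm at most $1/L$.

The bound $U\geq1/t$ is the comparison with flat space. For the two other bounds, take $L=\min(t,\rho(m)/2)$. On $[p',m]$ the curvature lies between $-C\rho(m)^{-2}$ and $-k^2$, where $k^2=\rho(m)^\beta/C$. Comparison gives $U(p',m)\leq C/L$, and the upper bound follows from \eqref{eq_forget}. Comparison for the Riccati equation also gives $U(p,m)\geq k\tanh(kL)$. This is the remaining lower bound if $t\geq\rho(m)/2$; otherwise $1/t\geq1$ suffices.
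\end{proof}

We fix $c_1\in(0,1]$ so small that the function $\lambda=c_1\rho^{\beta+1}$ satisfies
\begin{equation}\label{eq_lambda}
U(p,m')\geq\lambda(m)\quad\text{whenever } d(m,m')\leq\rho(m)/2.
\end{equation}
We have $\lambda\leq\rho\leq1$. With $\kappa=4/(\beta+1)\leq1$, the volume estimate gives, for $\delta,L>0$,
\begin{equation}\label{eq_kappa}
\mu\{\lambda\leq\delta\}\leq C\delta^\kappa,\qquad \int e^{-L\lambda}\dd\mu\leq CL^{-\kappa}.
\end{equation}

\subsection{Main estimate}

For a compact interval $I$ and $x,y\in\boX$, let
\[
d_I(x,y)=\sup_{s\in I}d(\gamma_x(s),\gamma_y(s)).
\]
Let $\boK(I,L)$ be the set of $\Gamma$-invariant functions $\boX\to[-1,1]$ that are $L$-Lipschitz for $d_I$. It increases with $I$ and $L$. If $f\in\boK(I,L)$, then $f\circ\Phi_t\in\boK(I+t,L)$.

\begin{thm}\label{thm_windows}
There exist $c,C>0$ such that the following holds for large $T$. Let $0\leq T_1\leq T_2\leq T$ with $T_2-T_1\geq T^{4/5}$. For $f\in\boK([0,T_1],T^2)$, $\psi\in\boK([T_2,T],T^2)$ and $\tau\in[0,1]$,
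\[
\left|\int_0^\tau\Cov(f\circ\Phi_s,\psi)\dd s\right|\leq CT^{-c}.
\]
\end{thm}

We deduce it from the next two propositions, proved in Sections \ref{sec_averages} and \ref{sec_hopf}.

\begin{prop}\label{prop_averages}
For large $T$, there exist conditional expectation operators $\Pi_a$ on $(M,\mu)$, $a\in[0,T]$, with the following properties for $a\leq T-7\ell$. Here $\omega=CT^{-\kappa/8}$.
\begin{enumerate}
\item If $\psi\in\boK([a+\ell,T],T^2)$, or if $\psi=\Pi_{a+7\ell}f$ with $|f|\leq1$, then $\norm{\Pi_a\psi-\psi}_1\leq\omega$.
\item If $f\in\boK([0,a],T^2)$, there exists $v\in\boK([a,a+3\ell],T^{\beta+13})$ such that $\norm{\Pi_af-v}_1\leq\omega$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop_hopf}
For every $c>0$ there exist $c',C>0$ such that the following holds for large $T$. Let
\[
u^-\in\boK([-6\ell,-\ell-1],T^{\beta+13}),\qquad u^+\in\boK([\ell,6\ell],T^{\beta+13}).
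\]
Assume that $u^+$ is $2$-Lipschitz along each flow line, and that $\norm{u^+-u^-}_1\leq T^{-c}$. Then $\norm{u^+-\int u^+\dd\mu}_1\leq CT^{-c'}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm_windows}]
Let $a_j=T_1+7j\ell$ and $u_j=\Pi_{a_j}f$, for $0\leq j\leq j_0=\lfloor T^{1/4}\rfloor$. For large $T$ we have $a_{j_0}+7\ell\leq T_2-1$. By the first item of Proposition \ref{prop_averages},
\[
\int u_ju_{j+1}\dd\mu=\int f\cdot\Pi_{a_j}u_{j+1}\dd\mu\geq\int fu_{j+1}\dd\mu-\omega=\norm{u_{j+1}}_2^2-\omega.
\]
Hence $\norm{u_j-u_{j+1}}_2^2\leq\norm{u_j}_2^2-\norm{u_{j+1}}_2^2+2\omega$. Summing, we find $j<j_0$ with
\[
\norm{u_j-u_{j+1}}_2^2\leq 1/j_0+2\omega\leq CT^{-\kappa/8}.
\]
Let $v_j$ and $v_{j+1}$ be the approximations of $u_j$ and $u_{j+1}$ given by the second item, and set
\[
u^-=\int_0^\tau v_j\circ\Phi_{s-a_j-5\ell}\dd s,\qquad
u^+=\int_0^\tau v_{j+1}\circ\Phi_{s-a_j-5\ell}\dd s.
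\]
These functions are $T^{\beta+13}$-Lipschitz for the intervals $[-5\ell,-2\ell+1]$ and $[2\ell,5\ell+1]$ respectively. They are $2$-Lipschitz along the flow, and $\norm{u^+-u^-}_1\leq T^{-\kappa/17}$. Proposition \ref{prop_hopf} applies. Since $\int u_j\dd\mu=\int f\dd\mu$, we obtain for some $c>0$
\begin{equation}\label{eq_const}
\norm{\int_0^\tau u_j\circ\Phi_s\dd s-\tau\int f\dd\mu}_1\leq CT^{-c}.
\end{equation}
Finally, for $s\in[0,1]$, the function $\psi_s=\psi\circ\Phi_{-s}$ belongs to $\boK([a_j+\ell,T],T^2)$. Therefore
\[
\int f\circ\Phi_s\cdot\psi\dd\mu=\int f\cdot\Pi_{a_j}\psi_s\dd\mu+O(\omega)=\int u_j\circ\Phi_s\cdot\psi\dd\mu+O(\omega).
\]
We integrate over $s$ and use \eqref{eq_const}.
\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}

We may assume that $\norm{f_i}_\theta\leq1$, that $t_0=0$, and that $T=t_k+1$ is large in terms of $k$. Set
\[
\tilde f_i(y)=\inf_{x\in\boX}\bigl(f_i(x)+Td_{[0,1]}(x,y)\bigr),
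\]
so that $\tilde f_i\in\boK([0,1],T)$. Only the points $x$ with $d_{[0,1]}(x,y)\leq2/T$ matter in the infimum.

Suppose that $\rho(y)\geq\eta=T^{-1/2}$. A vector $x$ is the image of $(\gamma_x(0),\gamma_x(\eta/4))$ under the map $(m,m')\mapsto-\nabla d_{m'}(m)$. On the $2/T$-neighborhood of $(\gamma_y(0),\gamma_y(\eta/4))$, this map has derivative at most $C/\eta$: in $m$ by \eqref{eq_U}, and in $m'$ because $\exp_m^{-1}$ is $1$-Lipschitz. The relevant points $x$ are thus within Sasaki distance $CT^{-1/2}$ of $y$. It follows that $\|\tilde f_i-f_i\|_1\leq CT^{-\theta/2}$.

Choose $j$ with $t_{j+1}-t_j\geq t_k/k$. Let $f=\prod_{i\leq j}f_i\circ\Phi_{t_i}$ and $\psi=\prod_{i>j}f_i\circ\Phi_{t_i}$. Theorem \ref{thm_windows} applies to the same products formed with the $\tilde f_i$, with $T_1=t_j+1$ and $T_2=t_{j+1}$. Flow lines have unit speed for the Sasaki metric, so $|f\circ\Phi_s-f|\leq ks^\theta$. Hence
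\[
|\Cov(f,\psi)|\leq k\tau^\theta+CT^{-\theta/2}+C\tau^{-1}T^{-c}.
\]
For $\tau=T^{-c/2}$, this is at most $CT^{-\alpha}$, where $\alpha>0$ does not depend on $k$. The theorem follows by induction on $k$. \qed

\section{Distortion of spheres}\label{sec_distortion}

\subsection{The derivative of the Jacobian}

Let $\gamma:[0,t]\to\boT$ be a unit speed geodesic from $p$ to $q$. In a parallel orthonormal frame of $\dot\gamma^\perp$, let $A(\tau)$ be the matrix of $w\m	apsto-R(w,\dot\gamma)\dot\gamma$. It is positive definite, and the Jacobi equation reads $\xi''=A\xi$. Let $Y$ and $Z$ be the matrix solutions with
\[
Y(0)=0,\quad Y'(0)=I,\qquad Z(t)=0,\quad Z'(t)=-I.
\]
Then $J(p,q)=\det Y(t)$. On $(0,t)$, put
\[
U=Y'Y^{-1}=U(p,\gamma(\tau)),\qquad S=-Z'Z^{-1}=U(q,\gamma(\tau)).
\]
These symmetric matrices satisfy $U'=A-U^2$ and $S'=S^2-A$. The Wronskian of $Z$ and $Y$ is constant:
\begin{equation}\label{eq_wronskian}
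Z^*Y'-Z'^*Y=Z^*(U+S)Y=Y(t)=Z(0)^*.
\end{equation}
So $J$ is symmetric and, for $m$ in the interior of $[p,q]$,
\begin{equation}\label{eq_product}
J(p,q)=J(p,m)\,J(q,m)\,\det\bigl(U(p,m)+U(q,m)\bigr).
\end{equation}

Define
\[
G=(U+S)^{-1},\qquad P=GU,\qquad E=\tr(GAG)+\tr(PP^*).
\]
We have $G\leq\min(\tau,t-\tau)$. The matrix $P$ tends to $I$ at $0$, and to $0$ at $t$. Although $G$ is large in almost flat directions, $E$ is always bounded on average.

\begin{lem}\label{lem_energy}
We have $(P-P^*)'=GA-AG$. Moreover, for every nonnegative nondecreasing $C^1$ function $w$ on $[0,t]$,
\[
\int_0^tEw\dd\tau\leq N\int_0^tw\dd\tau.
\]
\end{lem}
\begin{proof}
Since $U^2-S^2=(U+S)U-S(U+S)$, we have
\[
G'=G(U^2-S^2)G=UG-GS=P^*+P-I.
\]
Consequently $P'=GA+UGU-U$, which gives the first assertion. The function $\phi=\tr(PG)=\tr(GUG)$ satisfies
\[
\phi'=\tr(P'G)+\tr(PG')=E-2\tr(P-P^2).
\]
The matrix $P$ is conjugate to $G^{1/2}UG^{1/2}$, so its eigenvalues lie in $[0,1]$. Hence $E\leq\phi'+N$. Finally $0\leq\phi\leq\tr G$, so $\phi$ vanishes at both ends, and $\int\phi'w=-\int\phi w'\leq0$.
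\end{proof}

\begin{lem}\label{lem_derivative}
Let $\gamma_\sigma:[0,t]\to\boT$ be a smooth family of unit speed geodesics starting from $p$, and let $\xi=\partial_\sigma\gamma_\sigma$. Assume that $|\xi|\leq w$ along $\gamma_\sigma$, where $w$ is nondecreasing and $C^1$. Then
\[
\bigl|\partial_\sigma\log J(p,\gamma_\sigma(t))\bigr|
\leq C\left(\int_0^tw\dd\tau\right)^{1/2}\left(\int_0^t\rho(\gamma_\sigma)^{-4}w\dd\tau\right)^{1/2}.
\]
\end{lem}
\begin{proof}
Choose the parallel frames $(e_i)$ smoothly in $\sigma$. Differentiating the Jacobi equation gives $(Z^*\partial_\sigma Y'-Z'^*\partial_\sigma Y)'=Z^*(\partial_\sigma A)Y$. Thus $\partial_\sigma Y(t)=\int_0^tZ^*(\partial_\sigma A)Y\dd\tau$. By \eqref{eq_wronskian},
\[
\partial_\sigma\log J=\tr\bigl(Y(t)^{-1}\partial_\sigma Y(t)\bigr)=\int_0^t\tr\bigl((\partial_\sigma A)G\bigr)\dd\tau.
\]

Let $B$ be the matrix of the covariant derivative in $\sigma$ of the endomorphism $-R(\cdot,\dot\gamma_\sigma)\dot\gamma_\sigma$. Let $\Omega_{ji}=\langle\nabla_\sigma e_i,e_j\rangle$. Since this endomorphism is symmetric and kills $\dot\gamma_\sigma$, we have $\partial_\sigma A=B+A\Omega-\Omega A$. The entries of $\Omega'$ are $\langle R(\dot\gamma,\xi)e_i,e_j\rangle$, so $\norm{\Omega'}\leq C\rho^{-2}|\xi|$. We use Lemma \ref{lem_energy} and integrate by parts, noting that $P-P^*$ vanishes at both ends:
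\[
\left|\int_0^t\tr\bigl((A\Omega-\Omega A)G\bigr)\dd\tau\right|
=\left|\int_0^t\tr\bigl(\Omega'(P-P^*)\bigr)\dd\tau\right|
\leq C\int_0^t\sqrt E\,\rho^{-2}|\xi|\dd\tau.
\]

We claim that, at each time $\tau$,
\begin{equation}\label{eq_B}
|\tr(BG)|\leq C(1+\sqrt E)\rho^{-2}|\xi|.
\end{equation}
We may assume that $|\xi|=1$ at this time. The field $\xi$ is a normal Jacobi field vanishing at $0$, so $|\xi'|=|U\xi|\leq C/\min(\tau,\rho)$. If $\tau\leq\rho$, then $\norm{B}\leq C(\rho^{-3}+\rho^{-2}/\tau)$ and $\norm G\leq\tau$, and \eqref{eq_B} follows.

If $\tau>\rho$, we use the sign of the curvature, through Glaeser's inequality for nonnegative functions \cite{Gla}. Fix a unit vector $e\perp\dot\gamma$. Extend $e$, $\dot\gamma$ and $\xi'$ by parallel transport along $s\mapsto\exp(s\xi)$, $|s|\leq\rho/2$, and set
\[
H(s)=-\bigl\langle R(e,\dot\gamma+s\xi')(\dot\gamma+s\xi'),e\bigr\rangle\geq0.
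\]
Then $H(0)=\langle Ae,e\rangle\leq C\rho^{-2}$ and $H'(0)=\langle Be,e\rangle$. Moreover $|H''|\leq C\rho^{-4}$, by item (4) of Proposition \ref{prop_geometry}. Since $H\geq0$, Taylor's formula gives
\[
|H'(0)|\leq H(0)/s+C\rho^{-4}s\quad\text{for }0<s\leq\rho/2.
\]
We may take for $s$ a small fixed multiple of $\rho^2\sqrt{H(0)}$, and we get
\[
|\langle Be,e\rangle|\leq C\rho^{-2}\langle Ae,e\rangle^{1/2}.
\]
Applying this to an orthonormal eigenbasis of $G$ yields $|\tr(BG)|\leq C\rho^{-2}\tr(GAG)^{1/2}$. This proves \eqref{eq_B}.

Altogether, $|\partial_\sigma\log J|\leq C\int_0^t(1+\sqrt E)\rho^{-2}w\dd\tau$. The Cauchy--Schwarz inequality and Lemma \ref{lem_energy} conclude the proof.
\end{proof}

\subsection{The distortion weight}

Consider a segment $[p,m]$ of length $t\geq2$. Let $\rho_s$ and $\lambda_s$ be the values of $\rho$ and $\lambda$ at its point at distance $s$ from $m$. Define
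\[
h(s)=\exp\left(-\int_0^s\lambda_\tau\dd\tau\right),\qquad
W=\int_0^th(s)\dd s,\qquad V=\int_0^t\rho_s^{-4}h(s)\dd s,
\]
and
\[
D(p,m)=\sqrt{VW}.
\]
We have $V\geq W\geq1/2$. Each $s\in[0,t]$ is an endpoint of an interval of length $\rho_s$ contained in $[0,t]$. On this interval, $\rho\leq2\rho_s$ and $h\geq h(s)/e$. Thus $(h(s)/\rho_s)^3\leq h(s)\rho_s^{-3}\leq CV$, and
\begin{equation}\label{eq_hrho}
h(s)\leq C\,D(p,m)\,\rho_s.
\end{equation}

\begin{prop}\label{prop_distortion}
There exist $c_2\in(0,1/4]$ and $C>0$ with the following property. Let $t=d(p,m)\geq2$ and $r=d(m,m')\leq c_2/D(p,m)$. Let $\gamma$ and $\gamma'$ be the unit speed geodesics starting from $p$ and going through $m$ and $m'$. Then $\gamma'$ is defined on $[0,t]$, and
\begin{equation}\label{eq_contract}
d(\gamma(t-s),\gamma'(t-s))\leq 2rh(s)\leq h(s)\quad\text{for }s\in[0,t].
\end{equation}
Moreover,
\begin{equation}\label{eq_distort}
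|\log J(p,m')-\log J(p,m)|\leq CrD(p,m).
\end{equation}
\end{prop}
\begin{proof}
By \eqref{eq_hrho}, $r/\rho(m)$ is as small as we like if $c_2$ is small. Parametrize $[m,m']$ by arc length as $m_\sigma$, $0\leq\sigma\leq r$. Let $\gamma_\sigma$ be the unit speed geodesic from $p$ through $m_\sigma$. It reaches $m_\sigma$ at a time $t_\sigma$ with $|t_\sigma-t|\leq r$, so it is defined up to time $t$. The normal Jacobi field $\xi=\partial_\sigma\gamma_\sigma$ has norm at most $1$ at time $t_\sigma$. By \eqref{eq_U}, it has norm at most $2$ at time $t$.

Suppose that, for all parameters up to $\sigma$,
\begin{equation}\label{eq_boot}
d(\gamma_\sigma(t-s),\gamma(t-s))\leq\rho_s/2\quad\text{for all }s\in[0,t].
\end{equation}
Since $\xi'=U\xi$, the bound \eqref{eq_lambda} gives $|\xi(t-s)|\leq2h(s)$ for these parameters. The left hand side of \eqref{eq_boot} is then at most $2rh(s)$, which is at most $\rho_s/4$ by \eqref{eq_hrho} if $c_2$ is small. By continuity, \eqref{eq_boot} holds for all $\sigma\in[0,r]$. This proves \eqref{eq_contract}.

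Lemma \ref{lem_derivative}, with $w(\tau)=2h(t-\tau)$, now gives $|\partial_\sigma\log J(p,\gamma_\sigma(t))|\leq CD(p,m)$. It remains to move from $\gamma'(t)$ to $m'$ along $\gamma'$. The radial derivative of $\log J$ is $\tr U$, so this costs at most $Cr/\rho(m)\leq CrD(p,m)$.
\end{proof}

The following crude consequence is all we need in Section \ref{sec_averages}.

\begin{cor}\label{cor_crude}
Let $T$ be large, and let $[p,m]\subset\{\rho\geq1/T\}$ have length in $[3,2T]$. Then $D(p,m)\leq2T^3$. If $d(p,p')$ and $d(m,m')$ are at most $T^{-4}$, then
\[
|\log J(p',m')-\log J(p,m)|\leq C/T.
\]
\end{cor}
\begin{proof}
The first bound is clear. For the second, apply \eqref{eq_distort} twice, using the symmetry of $J$. The intermediate segment $[p,m']$ lies in $\{\rho\geq1/(2T)\}$, by convexity of the distance.
\end{proof}

\subsection{Joining a past to a future}

\begin{lem}\label{lem_bracket}
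Let $p,q\neq m$, and assume that $|\nabla d_p(m)+\nabla d_q(m)|\leq r\leq\lambda(m)\rho(m)/4$. Then the point $m'$ of $[p,q]$ closest to $m$ satisfies $d(m,m')\leq r/\lambda(m)$, and
\[
0\leq d(p,m)+d(m,q)-d(p,q)\leq r^2/\lambda(m).
\]
\end{lem}
\begin{proof}
The triangle $pmq$ is obtuse at $m$, so $m'$ is interior to $[p,q]$. Restrict $d_p$ and $d_q$ to $[m,m']$, oriented towards $m'$. They are convex, and their derivatives vanish at $m'$, so these derivatives are nonpositive. The derivative of $F=d_p+d_q$ is at least $-r$ at $m$, hence everywhere. So both derivatives lie in $[-r,0]$.

By \eqref{eq_lambda}, we get $F''\geq2(1-r^2)\lambda(m)\geq\lambda(m)$ within distance $\rho(m)/2$ of $m$. As $F'$ stays in $[-r,0]$, this forces $d(m,m')\leq r/\lambda(m)$. Then $F(m)-F(m')\leq r^2/\lambda(m)$.
\end{proof}

\section{Recurrence estimates}\label{sec_recurrence}

In this section we use only the invariance of $\mu$. For $x\in\boX$, let $h_x$, $W(x)$, $V(x)$ and $D(x)$ be the quantities attached to the segment with $p=\gamma_x(-2T)$ and $m=\pi x$. Note that $D(\gamma_x(-t),\pi x)\leq D(x)$ for $2\leq t\leq2T$.

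\begin{lem}\label{lem_typical}
For large $T$,
\begin{gather}
\mu\Bigl\{x: \min_{|s|\leq2T}\rho(\Phi_sx)<1/T\Bigr\}\leq CT^{-2},\label{eq_deep}\\
\mu\Bigl\{x: \int_0^\ell\lambda(\Phi_sx)\dd s<\sqrt\ell\Bigr\}\leq CT^{-\kappa/4}.\label{eq_clock}
\end{gather}
\end{lem}
\begin{proof}
A trajectory in the first set spends a time at least $1/T$ in $\{\rho\leq2/T\}$ during $[-3T,3T]$. The expectation of this time is at most $CT^{-3}$, which gives \eqref{eq_deep}. By Jensen's inequality and \eqref{eq_kappa}, for all $u,L>0$,
\begin{equation}\label{eq_jensen}
\int\exp\left(-u\int_0^L\lambda\circ\Phi_s\dd s\right)\dd\mu\leq\int e^{-uL\lambda}\dd\mu\leq C(uL)^{-\kappa}.
\end{equation}
With $L=\ell$ and $u=\ell^{-1/2}$, this gives \eqref{eq_clock}.
\end{proof}

The next estimate takes the place of the Eskin--Masur inequality used in \cite{AG}. The point is that its exponent is larger than $1$. The telescoping in the proof is a weighted form of Kac's formula. A related summation appears in the tail bound of \cite{SC}.

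\begin{prop}\label{prop_tail}
For $2\leq L\leq T$,
\[
\int_{\{D>L\}}\lambda\dd\mu\leq CL^{-1-\kappa/3}\log T.
\]
\end{prop}
\begin{proof}
Let $F\geq0$ be a function on $M$, and let $0\leq L'\leq2T$. The change of variables $y=\Phi_{-s}x$ gives
\begin{align}
\int\lambda(x)\int_{L'}^{2T}F(\Phi_{-s}x)h_x(s)\dd s\dd\mu(x)
&=\int F(y)\int_{L'}^{2T}\lambda(\Phi_sy)\,e^{-\int_0^s\lambda(\Phi_\tau y)\dd\tau}\dd s\dd\mu(y)\notag\\
&\leq\int F(y)\,e^{-\int_0^{L'}\lambda(\Phi_\tau y)\dd\tau}\dd\mu(y).\label{eq_kac}
\end{align}

Take first $F=1$. If $W(x)>2L'$, then $\int_{L'}^{2T}h_x\geq L'$. With \eqref{eq_jensen}, we obtain for $0<L'\leq2T$
\[
\int_{\{W>2L'\}}\lambda\dd\mu\leq C(L')^{-1-\kappa}.
\]

Take now $L'=0$ and $F=\min(\rho^{-4},T^4)$, whose integral is at most $C\log T$. Outside the set in \eqref{eq_deep}, the inner integral on the left of \eqref{eq_kac} equals $V(x)$. Therefore, for $L''>0$,
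\[
\int_{\{V>L''\}}\lambda\dd\mu\leq C(\log T)/L''+CT^{-2}.
\]

If $D>L$, then $W>L^{1-\kappa/3}$ or $V>L^{1+\kappa/3}$. Since $(1-\kappa/3)(1+\kappa)\geq1+\kappa/3$, the result follows.
\end{proof}

\section{Averages along stable spheres}\label{sec_averages}

In this section, we prove Proposition \ref{prop_averages}.

Consider the $(1/T)$-covering, whose balls have radius $s=T^{-\beta-5}$. Make its balls disjoint by removing from each one the preceding ones. Lift each of the resulting sets to $\boT$, separately in each lift of its ball. We get a countable $\Gamma$-invariant family of disjoint sets of diameter at most $T^{-4}$, that we call \emph{small cells}. The complement of their union counts as one more cell.

Let $\epsilon=T^{-\beta-6}$. The $\epsilon$-neighborhoods of the boundary spheres have total volume at most $C\epsilon/s=C/T$ in $\boT/\Gamma$. So, for $m$ outside a set of volume $C/T$ modulo $\Gamma$, the ball $B(m,\epsilon)$ lies in a small cell.

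For $x\in\boX$, let $\boA_a(x)$ be the set of $y\in\boX$ such that $\gamma_y(T)=\gamma_x(T)$ and such that $\gamma_y(a)$ is in the same cell as $\gamma_x(a)$. The map $\Phi_T$ identifies $\boA_a(x)$ with a subset of the unit tangent sphere at $\gamma_x(T)$. We define $\Pi_af(x)$ as the average of $f$ over $\boA_a(x)$ for the round measure. The round measures are the conditional measures of $\mu$ on the fibers of $\pi$, so $\Pi_a$ is a conditional expectation on $M$.

Fix $a\leq T-7\ell$, and let $b=a+2\ell$. We say that $x$ is \emph{regular} if:
\begin{itemize}
\item $\rho(\gamma_x(t))\geq1/T$ for $|t|\leq2T$;
\item each of the balls $B(\gamma_x(a),\epsilon)$ and $B(\gamma_x(a+7\ell),\epsilon)$ lies in a small cell;
\item $\int_a^{a+\ell}\lambda(\gamma_x(t))\dd t\geq\sqrt\ell$ and $\lambda(\gamma_x(b))\geq\ell^{-1/2}$.
\end{itemize}
By Lemma \ref{lem_typical} and \eqref{eq_kappa}, the other points have measure at most $CT^{-\kappa/4}$.

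Let $x$ be regular and $y\in\boA_a(x)$. Then $d(\gamma_x(a),\gamma_y(a))\leq T^{-4}$, while $D(\gamma_x(T),\gamma_x(a))\leq2T^3$. By \eqref{eq_contract},
\begin{equation}\label{eq_atom}
d_{[a+\ell,T]}(x,y)\leq e^{-\sqrt\ell}.
\end{equation}
A function in $\boK([a+\ell,T],T^2)$ therefore varies by at most $2T^2e^{-\sqrt\ell}$ on $\boA_a(x)$. Moreover $\boA_a(x)\subset\boA_{a+7\ell}(x)$, so $\Pi_{a+7\ell}f$ is constant on $\boA_a(x)$. This proves the first item of the proposition.

Let $\boX'$ be the set of regular points $x$ such that $\boA_a(x)$ has positive round measure, and contains a proportion at most $T^{-\kappa/8}$ of nonregular points. We also require that almost every unit vector at $\gamma_x(T)$ belongs to $\boX$, which discards a null set. By Markov's inequality, the complement of $\boX'/\Gamma$ has measure at most $CT^{-\kappa/8}$. Put $\epsilon'=T^{-\beta-12}$.

\begin{lem}\label{lem_compare}
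Let $f\in\boK([0,a],T^2)$. If $x,z\in\boX'$ and $d_{[a,a+3\ell]}(x,z)\leq\epsilon'$, then
\[
|\Pi_af(x)-\Pi_af(z)|\leq CT^{-\kappa/8}.
\]
\end{lem}
\begin{proof}
We first write both averages as integrals over $\boT$. Let $q=\gamma_x(T)$, and
\[
\Sigma=\{\gamma_y(-t): y\in\boA_a(x),\ 0\leq t\leq1\}.
\]
A point $p\in\Sigma$ determines $y=y(p)$ and $t$. In these coordinates, the measure $\sigma=\dd p/J(p,q)$ on $\Sigma$ is the product of the round measure and of $\dd t$. Hence $\Pi_af(x)$ is the $\sigma$-average of $f(y(p))$. Define $q'$, $\Sigma'$, $y'(p)$ and $\sigma'$ in the same way from $z$.

Let $\Sigma_0\subset\Sigma$ be the set of points for which $y$ is regular and $t\in[1/T,1-1/T]$. It carries a proportion at least $1-CT^{-\kappa/8}$ of $\sigma$. We claim that almost every $p\in\Sigma_0$ belongs to $\Sigma'$ and satisfies
\begin{equation}\label{eq_claim}
|f(y(p))-f(y'(p))|\leq1/T,\qquad
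\frac{J(p,q)}{J(p,q')}=K\bigl(1+O(\ell^{-1/2})\bigr),
\end{equation}
where $K=J(q,\gamma_x(b))/J(q',\gamma_z(b))$ does not depend on $p$.

\smallskip
\emph{First step: the two geodesics from $p$ are close.}
Let $p=\gamma_y(-t)\in\Sigma_0$ and $m=\gamma_y(b)$. By \eqref{eq_atom}, $d_{[a+\ell,a+3\ell]}(y,z)\leq2\epsilon'$. By convexity, the point of $[m,q']$ at distance $1$ from $m$ is within $C\epsilon'$ of $\gamma_z(b+1)$, and therefore of $\gamma_y(b+1)$. Since $\exp_m^{-1}$ is $1$-Lipschitz,
\[
|\nabla d_p(m)+\nabla d_{q'}(m)|\leq C\epsilon'.
\]
As $\lambda(m)\geq\ell^{-1/2}$, Lemma \ref{lem_bracket} shows that $[p,q']$ passes within $T\epsilon'$ of $m$.

Parametrize this segment as $\gamma_{y'}$, with $\gamma_{y'}(T)=q'$ and $\gamma_{y'}(-t')=p$. For almost every $p$, we have $y'\in\boX$. The triangle inequality shows that $|t-t'|$ and $d(\gamma_{y'}(b),m)$ are at most $CT\epsilon'$. Comparing $\gamma_{y'}$ by convexity with $\gamma_y$ before time $b$, and with $\gamma_z$ after time $b$, we get
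\begin{equation}\label{eq_close}
d_{[0,a+3\ell]}(y,y')\leq CT\epsilon'<\epsilon.
\end{equation}
Since $x$ and $y$ are regular, the geodesics $\gamma_{y'}$, $\gamma_y$, $\gamma_x$ and $\gamma_z$ are all in the same cell at time $a$. Thus $y'\in\boA_a(z)$ and $p\in\Sigma'$. The first estimate in \eqref{eq_claim} also follows from \eqref{eq_close}.

\smallskip
\emph{Second step: the Jacobians are almost proportional.}
Let $m^\pm=\gamma_y(b\pm\ell)$. By \eqref{eq_forget} and \eqref{eq_lambda}, replacing $p,q$ by $m^-,m^+$ in $\det(U(p,m)+U(q,m))$ multiplies this determinant by $1+O(1/(\ell\lambda(m)))=1+O(\ell^{-1/2})$. Using \eqref{eq_product} twice, we obtain
\[
J(p,q)=J(p,m)\,J(q,m)\,\frac{J(m^-,m^+)}{J(m^-,m)J(m^+,m)}\,\bigl(1+O(\ell^{-1/2})\bigr).
\]
The same formula holds for $J(p,q')$, with the points of $\gamma_{y'}$ at times $b$ and $b\pm\ell$. By \eqref{eq_close} and Corollary \ref{cor_crude}, the corresponding factors not involving $q$ or $q'$ agree up to $1+O(1/T)$. By the same corollary, and with the same accuracy, the two remaining factors are $J(q,\gamma_x(b))$ and $J(q',\gamma_z(b))$. This proves \eqref{eq_claim}.

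\smallskip
\emph{Third step: conclusion.}
The claim gives $\sigma'(\Sigma')\geq K(1-CT^{-\kappa/8})\sigma(\Sigma)$. Exchanging $x$ and $z$ replaces $K$ by $1/K$. Hence
\[
\sigma'(\Sigma')=K\bigl(1+O(T^{-\kappa/8})\bigr)\sigma(\Sigma).
\]
After normalization, the densities of $\sigma$ and $\sigma'$ thus agree on $\Sigma_0$ up to a factor $1+O(T^{-\kappa/8})$, and both measures give mass $O(T^{-\kappa/8})$ to the complement of $\Sigma_0$. The lemma follows from the first estimate in \eqref{eq_claim}.
\end{proof}

To finish the proof of Proposition \ref{prop_averages}, set
\[
v(z)=\min\Bigl(1,\ \inf_{x\in\boX'}\bigl(\Pi_af(x)+2d_{[a,a+3\ell]}(x,z)/\epsilon'\bigr)\Bigr).
\]
This function belongs to $\boK([a,a+3\ell],T^{\beta+13})$. By Lemma \ref{lem_compare}, it is within $CT^{-\kappa/8}$ of $\Pi_af$ on $\boX'$. \qed

\section{An effective Hopf argument}\label{sec_hopf}

In this section, we prove Proposition \ref{prop_hopf}. We may assume that $c\leq\kappa/4$. Set
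\[
r=T^{-c/2},\qquad \delta=r^{\kappa/(12N)}.
\]
For a function $u$ on $M$, let $\bar u$ be the function on $\boT/\Gamma$ obtained by averaging $u$ over the fibers of $\pi$.

\begin{lem}\label{lem_fibers}
Let $u^-\in\boK([-T,-\ell],T^{\beta+13})$ and $u\in\boK([\ell,T],T^{\beta+13})$. Assume that $u$ is $2$-Lipschitz along flow lines, and that $\norm{u-u^-}_1\leq r^2$. Then, for large $T$,
\[
\norm{u-\bar u\circ\pi}_1\leq C\delta^\kappa.
\]
\end{lem}
\begin{proof}
Let $\nu$ be the following measure on quadruples $(x,y,t,t')$ modulo $\Gamma$. The vector $x$ is distributed according to the restriction of $\mu$ to $\{\lambda\geq\delta\}$. The vector $y$ is uniform among the unit vectors at $m=\pi x$ making an angle at most $r$ with $x$. The times $t,t'$ are independent and uniform in $[T,T+1]$. Then $y$ has the same distribution as $x$. Put
\[
p=\gamma_x(-t),\qquad q=\gamma_y(t').
\]

\emph{First step: bad quadruples.}
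A quadruple is \emph{good} if $D(x)$ and $D(-y)$ are at most $c_2\delta/r$, and if $h_x(\ell)$ and $h_{-y}(\ell)$ are at most $e^{-\sqrt\ell}$. By Proposition \ref{prop_tail} and \eqref{eq_clock}, the other quadruples have measure at most
\begin{equation}\label{eq_bad}
C\delta^{-1}(r/\delta)^{1+\kappa/3}\log T+CT^{-\kappa/4}\leq C\delta^{-3}r^{1+\kappa/3}\log T.
\end{equation}

\emph{Second step: the geodesic with the past of $x$ and the future of $y$.}
Consider a good quadruple. We have $|\nabla d_p(m)+\nabla d_q(m)|=|x-y|\leq r\leq\delta^2/4$. By Lemma \ref{lem_bracket}, $[p,q]$ contains a point $m'$ within $r/\delta$ of $m$, and its length is $t+t'-\Delta$ with $0\leq\Delta\leq r^2/\delta$. Let $z$ be the unit vector such that
\[
\gamma_z(-t)=p,\qquad\gamma_z(t'-\Delta)=q.
\]
Proposition \ref{prop_distortion} applies to $(p,m,m')$ and to $(q,m,m')$. By \eqref{eq_contract},
\[
d_{[-T,-\ell]}(x,z)\leq e^{-\sqrt\ell},\qquad d_{[\ell,T]}(y,\Phi_{-\Delta}z)\leq e^{-\sqrt\ell}.
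\]
The next step shows that $z\in\boX$ almost surely. Therefore
\begin{equation}\label{eq_chain}
|u^-(x)-u(y)|\leq|u^-(z)-u(z)|+2T^{\beta+13}e^{-\sqrt\ell}+2r^2/\delta.
\end{equation}
Moreover, \eqref{eq_product} at $m'$, together with \eqref{eq_U} and \eqref{eq_distort}, gives
\begin{equation}\label{eq_JJ}
J(p,q)\leq C\delta^{-N}J(p,m)J(q,m).
\end{equation}

\emph{Third step: on good quadruples, the distribution of $z$ is at most $C\delta^{-2N}\mu$.}
All maps are $\Gamma$-equivariant, so we may compute in $\boT$. By polar coordinates at $m$ and \eqref{eq_JJ}, the restriction of $\nu$ to good quadruples is bounded by
\[
\frac{C}{r^{N-1}}\,\frac{\dd m\dd p\dd q}{J(p,m)J(q,m)}\leq\frac{C\delta^{-N}}{r^{N-1}}\,\frac{\dd m\dd p\dd q}{J(p,q)}.
\]
The vector $z$ depends only on $(p,q,t)$. When these are fixed, $m$ lies in the part of the sphere $\{d_p=t\}$ which is within $2r/\delta$ of $\pi z$. This part has area at most $C(r/\delta)^{N-1}$. Indeed, pushing it away from $p$ for a time $r/\delta$ does not decrease its area, and sweeps out a subset of $B(\pi z,3r/\delta)$. This ball has volume at most $C(r/\delta)^N$, since $r/\delta$ is much smaller than $\rho(m)$.

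By the coarea formula, the distribution of $(p,q,t)$ is thus at most
\[
C\delta^{-2N}\dd p\dd q\dd t/J(p,q).
\]
Let $t''=d(p,q)-t$. By polar coordinates at $p$ and the invariance of the Liouville measure, $\dd p\dd q\dd t/J(p,q)$ is a constant multiple of $\dd\mu(z)\dd t\dd t''$. Since $t$ and $t''$ lie in $[T-1,T+1]$, the assertion follows.

\smallskip
\emph{Fourth step: from scale $r$ to scale $1$.}
We integrate \eqref{eq_chain} over good quadruples, add \eqref{eq_bad}, and replace $u^-(x)$ by $u(x)$ at a cost $r^2$. This gives
\begin{equation}\label{eq_scale_r}
\int|u(x)-u(y)|\dd\nu\leq C\delta^{-2N}r^{1+\kappa/3}\log T=Cr^{1+\kappa/6}\log T.
\end{equation}
Let $\phi(\vartheta)$ be the same integral with $y$ uniform among the vectors at angle exactly $\vartheta$ from $x$. Cutting an arc of great circle into $k$ equal parts shows that $\phi(\vartheta)\leq k\phi(\vartheta/k)$. With $k=\lceil\pi/r\rceil$, we get
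\[
\int_{\{\lambda\geq\delta\}}|u-\bar u\circ\pi|\dd\mu
\leq C\int_0^\pi\phi(\vartheta)\vartheta^{N-2}\dd\vartheta
\leq Ck^N\int_0^r\phi(\vartheta)\vartheta^{N-2}\dd\vartheta.
\]
The right hand side is at most $C/r$ times the left hand side of \eqref{eq_scale_r}. It is therefore at most $Cr^{\kappa/6}\log T\leq C\delta^\kappa$. By \eqref{eq_kappa}, the set $\{\lambda<\delta\}$ also contributes at most $C\delta^\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_hopf}]
Write $u=u^+$. For each $s\in[0,1]$, Lemma \ref{lem_fibers} applies to $u^-\circ\Phi_s$ and $u\circ\Phi_s$. In particular, $u\circ\Phi_s$ is invariant under the flip $\iota:x\mapsto-x$, up to an error $C\delta^\kappa$ in $L^1$. As $\Phi_s\circ\iota=\iota\circ\Phi_{-s}$, the functions
\[
u\circ\Phi_s,\qquad u\circ\Phi_s\circ\iota=u\circ\iota\circ\Phi_{-s},\qquad u\circ\Phi_{-s}
\]
are within $C\delta^\kappa$ of each other. Hence $\norm{u\circ\Phi_t-u}_1\leq C\delta^\kappa$ for $t\in[0,2]$. Using Lemma \ref{lem_fibers} once more,
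\begin{equation}\label{eq_base}
\int|\bar u(\gamma_x(t))-\bar u(\gamma_x(0))|\dd\mu(x)\leq C\delta^\kappa\quad\text{for }t\in[0,2].
\end{equation}

Let $\eta$ be small, and let $(B_i)$ be the $\eta$-covering, with radius $s=\eta^{\beta+5}$. Write $2B_i$ for the concentric ball of radius $2s$, and $b_i$ for the average of $\bar u$ over $2B_i$. By polar coordinates and \eqref{eq_base},
\[
\int_{2B_i}\int_{2B_i}|\bar u(m)-\bar u(m')|\dd m\dd m'\leq C\delta^\kappa,
\]
and therefore $\int_{2B_i}|\bar u-b_i|\leq Cs^{-N}\delta^\kappa$. If $B_i$ meets $B_j$, then $2B_i\cap2B_j$ contains a ball of radius $s$, so $|b_i-b_j|\leq Cs^{-2N}\delta^\kappa$. The set $\{\rho\geq\eta\}/\Gamma$ is connected and there are at most $Cs^{-N}$ balls. All the $b_i$ are thus within $Cs^{-3N}\delta^\kappa$ of $b_1$, and
\[
\norm{u-b_1}_1\leq C\eta^{-3N(\beta+5)}\delta^\kappa+C\eta^4.
\]
It remains to take for $\eta$ a small enough positive power of $\delta$.
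\end{proof}

This completes the proof of Theorem \ref{thm_main}, and of the Main Theorem.

\appendix
\section{}

We prove items (4) and (5) of Proposition \ref{prop_geometry}. Let $X=\HH/\Lambda$ be a point of $\boT$. Its tangent space is the space of harmonic Beltrami differentials, with the $L^2$ norm $\norm\cdot_2$ for the hyperbolic area.

\subsection{Derivatives of the curvature}

We use McMullen's quasi-Fuchsian extension of the metric \cite{McM}, as in \cite{BMW}, but we keep track of $L^2$ norms, as in \cite{Wol17}. First, every harmonic $\nu$ satisfies
\begin{equation}\label{eq_sup}
\norm\nu_\infty\leq C\rho^{-1}\norm\nu_2.
\end{equation}
Outside the standard cusp neighborhoods, a unit disk of $\HH$ covers its image at most $C\rho^{-2}$ times, and \eqref{eq_sup} follows from the mean value inequality. Inside them, it follows from the maximum principle.

Let $\nu_1,\nu_2$ be harmonic, with supremum norms less than $1/2$. Write $\nu^*(\zeta)=\overline{\nu(\bar\zeta)}$. Let $w$ be the normalized quasiconformal map with coefficient $\nu_1$ on $\HH$ and $\nu_2^*$ on the lower half-plane $\HH^-$. For harmonic $\xi_1,\xi_2$, set
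\[
Q=\iint_{(\HH\times\HH^-)/\Lambda}\frac{\xi_1(z)\,\xi_2^*(\zeta)\,\partial w(z)^2\,\partial w(\zeta)^2}{(w(z)-w(\zeta))^4}\dd^2z\dd^2\zeta.
\]
When $\nu_1=\nu_2=\nu$, this is, up to a universal factor, the Weil--Petersson product of the coordinate vectors $\xi_1,\xi_2$ at the point with Bers coordinate $\nu$. This is the kernel formula for the harmonic projection \cite{Ahl}, pulled back by $w$. The integrand is holomorphic in $(\nu_1,\nu_2^*)$.

Let $e(z)$ be the Euclidean distance from $w(z)$ to $w(\R)$. By quasisymmetry, the image of the disk of radius $|\Ima z|/2$ around $z$ has diameter at most $Ce(z)$. On this disk, the Beltrami coefficient has gradient at most $C/|\Ima z|$. Schauder's estimate then gives $|\Ima z|\,|\partial w(z)|\leq Ce(z)$. Since $|\partial w|^2$ is at most $4/3$ times the Jacobian of $w$,
\[
|\Ima z|^2|\partial w(z)|^2\int_{\HH^-}\frac{|\partial w(\zeta)|^2\dd^2\zeta}{|w(z)-w(\zeta)|^4}
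\leq Ce(z)^2\int_{|u|\geq e(z)}\frac{\dd^2u}{|u|^4}\leq C.
\]
The same holds with $z$ and $\zeta$ exchanged. By Schur's test, $|Q|\leq C\norm{\xi_1}_2\norm{\xi_2}_2$.

Take linear coordinates on the harmonic differentials which are orthonormal for $\norm\cdot_2$. By \eqref{eq_sup}, the coefficients of the metric extend to holomorphic functions bounded by $C$ on a complex ball of radius $\rho/C$. By Cauchy's inequality, their derivatives of order $k$ at the origin are at most $C_k\rho^{-k}$. At the origin the metric is the identity, and $\nabla^jR$ is a universal polynomial in these derivatives, of total order $j+2$. This proves item (4).

\subsection{Upper bound for the curvature}

A more precise bound is given in \cite{Wol19}. Let $\nu_1,\nu_2$ be harmonic, with $\norm{\nu_i}_2=1$ and $\Rea\int\nu_1\bar\nu_2=0$. Let $\mathsf G(z,\zeta)>0$ be the kernel of the positive operator $2(2-\Delta)^{-1}$ on $X$, and put
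\[
(i\bar j,k\bar l)=\iint\mathsf G(z,\zeta)\,(\nu_i\bar\nu_j)(z)\,(\nu_k\bar\nu_l)(\zeta).
\]
By the formula of Tromba \cite{Tro} and Wolpert \cite{Wol86}, the curvature of the plane spanned by $\nu_1$ and $\nu_2$ is a fixed negative multiple of
\[
\bigl[(1\bar2,2\bar1)-\Rea(1\bar2,1\bar2)\bigr]+\bigl[(1\bar1,2\bar2)-\Rea(1\bar2,1\bar2)\bigr].
\]
The first bracket is twice the quadratic form of $\mathsf G$ evaluated on $\Ima(\nu_1\bar\nu_2)$, so it is nonnegative. The second one equals $\frac12\iint\mathsf G|F|^2$, where
\[
F(z,\zeta)=\nu_1(z)\bar\nu_2(\zeta)-\nu_2(z)\bar\nu_1(\zeta).
\]
Moreover $\iint|F|^2=2-2\Rea\bigl[(\int\nu_1\bar\nu_2)^2\bigr]\geq2$.

Normalize each cusp so that its stabilizer is generated by $z\mapsto z+1$, and let $X_0$ be the complement of the regions $\{\Ima z>2\}$. Fourier expansions in $\{\Ima z>1\}$ show that $\int_X|\nu|^2\leq C\int_{X_0}|\nu|^2$ for every harmonic $\nu$. Applying this in each variable, we get $\iint_{X_0\times X_0}|F|^2\geq1/C$.

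By the collar lemma, $X_0$ has diameter at most $C(1+|\log\rho|)$. The kernel $\mathsf G$ dominates the corresponding kernel of $\HH$, which is at least $e^{-2t}/C$ at distance $t$. Hence $\mathsf G\geq\rho^\beta/C$ on $X_0\times X_0$ if $\beta$ is large enough. This proves item (5).

\end{document}
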